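\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Ht}{\mathbf H^2}
\newcommand{\X}{\mathcal X}
\newcommand{\D}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainA}{Theorem A}
\newtheorem*{mainB}{Theorem B}
\numberwithin{equation}{section}

\begin{document}
\title[Dynamics on $\mathrm{GL}(2,\R)$-characters]{Dynamics of the Automorphism Group on the $\mathrm{GL}(2,\R)$-Characters of a Free Group of Rank at Least Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

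\begin{abstract}
Goldman and Stantchev found a decomposition into a proper part and an ergodic part for the action of $\Out(F_2)$ on characters of isometric actions on the hyperbolic plane that do not preserve orientation. We obtain this decomposition in every rank $n\ge3$, on every component of the $\PGL(2,\R)$-character variety. The proper part $\Omega$ consists of the holonomies of convex cocompact surfaces, of finite-area surfaces with one cusp, and of closed surfaces with one cone point of any angle less than $2\pi$, orientable or not. The action on its complement is ergodic. Moreover, \emph{every} faithful character outside $\overline\Omega$ has an orbit that is dense outside $\overline\Omega$ in its component, and these characters carry only one invariant Radon measure up to scale. We also show that $\Omega$ is the primitive-stable set, and that $\overline\Omega$ is the set of representations that are discrete and faithful on all proper free factors.
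\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\pi$ be a free group of rank $n$, and let $G=\PGL(2,\R)$ be the full isometry group of $\Ht$. Recording which elements reverse orientation assigns to a representation its Stiefel--Whitney class $\omega\in H^1(\pi;\Z/2)$. These classes index the $2^n$ components of $\Hom(\pi,G)$. Let $\X_\omega$ be the manifold of conjugacy classes of Zariski dense representations of class $\omega$, and let $\Gamma_\omega\subset\Out(\pi)$ be the stabilizer of $\omega$. Haar measure on $G^n$ induces a $\Gamma_\omega$-invariant measure on $\X_\omega$.

For $n=2$ the action preserves the commutator trace $\kappa$. Goldman \cite{Go03} described it for $\omega=0$. For $\omega\neq0$, Goldman and Stantchev \cite[Theorem A]{GS} showed that on each level set $\kappa^{-1}(c)$ with $c<2$ it is proper on the Fricke space of the one-holed M\"obius band and ergodic on the complement. Goldman, McShane, Stantchev and Tan \cite{GMST} continued this work. For $c>2$ they found a domain of discontinuity which includes Klein bottles with one cone point.

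We prove the corresponding theorem in all higher ranks, where a whole component takes the place of a level set. Our interest is in the $2^n-1$ classes $\omega\ne0$, but the proofs do not need this restriction.

Let $\Omega\subset\Hom(\pi,G)$ be the set of holonomies, with arbitrary markings, of the following hyperbolic surfaces, orientable or not:
\begin{enumerate}
\item[(a)] compact surfaces with nonempty geodesic boundary;
\item[(b)] complete surfaces of finite area with exactly one cusp;
\item[(c)] closed surfaces with exactly one cone point, of angle in $(0,2\pi)$.
\end{enumerate}
In (c), $\pi$ is the fundamental group of the complement of the cone point. Write $\Omega_\omega$ for the corresponding subset of $\X_\omega$. When $\omega\ne0$, all three types occur in every rank.

\begin{mainA}
Let $n\ge3$ and $\omega\in H^1(\pi;\Z/2)$.
\begin{itemize}
\item The set $\Omega_\omega$ is open, its boundary has measure zero, and $\Gamma_\omega$ acts properly discontinuously on it.
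\item The group $\Gamma_\omega$ acts ergodically on $\X_\omega-\Omega_\omega$.
\item Every faithful character in $\X_\omega-\overline\Omega_\omega$ has an orbit that is dense in $\X_\omega-\overline\Omega_\omega$. Up to scale, Haar measure is the only invariant Radon measure on this set that is carried by faithful characters.
\end{itemize}
\end{mainA}

Theorem A rests on two descriptions of $\Omega$ which have no exceptional set.

\begin{mainB}
Let $n\ge3$ and $\rho\in\Hom(\pi,G)$.
\begin{enumerate}
\item $\rho\in\Omega$ if and only if $\rho$ is primitive-stable.
\item $\rho\in\overline\Omega$ if and only if $\rho$ is discrete and faithful on every proper free factor of $\pi$.
\end{enumerate}
\end{mainB}

Primitive stability is due to Minsky \cite{Mi}, who showed that it defines a domain of discontinuity containing non-discrete representations. Gelander and Minsky \cite{GM} proved, for connected target groups, that the action is minimal and ergodic on the \emph{redundant} representations, those for which some proper free factor has dense image. These results leave open whether anything of positive measure lies between the two sets; see \cite{Lu}. Our theorems show that for $G$ nothing does. In rank two, the primitive-stable representations into $G$ are described by Kim, Tan and Zhang \cite[Appendix A]{KTZ}. Nair \cite{Na} proved primitive stability for orientable surfaces with one cone point of angle less than $\pi$. For larger angles, geodesics may run through the cone point, and one-sided curves cause further difficulties.

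We do not determine the orbit closures in the null set $\partial\Omega$, beyond what Theorem~\ref{T:classify} says, nor those of all non-faithful characters. The question for $\PSL(2,\C)$ is not treated.

Section~\ref{S:fricke} shows that $\Omega$ is primitive-stable. Section~\ref{S:classify} classifies the representations in Theorem~B(2). There the trace reduction of \cite{GS} is replaced by shortening a graph, in the manner of White's carrier graphs \cite{Wh}. Section~\ref{S:action} adapts the argument of \cite{GM} to the disconnected group $G$ and proves Theorem~A.

\section{Background}

From now on $n\ge3$.

\subsection{Lines and primitive stability}\label{SS:ps}
A \emph{tree} is a simplicial tree $T$ with a free cocompact action of $\pi$. A \emph{line} is a bi-infinite reduced edge path. It is determined by its ends in $\partial\pi$, so it can be viewed in any tree. A \emph{network} for $\rho$ is a $\rho$-equivariant map $f:T\to\Ht$ that is geodesic on edges.

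Let $\PP$ be the closure of the set of axes of primitive elements. Then $\rho$ is \emph{primitive-stable} if $f$ maps the lines of $\PP$ to uniform quasigeodesics. Since $G\subset\PSL(2,\C)$, the following facts from \cite[\S3]{Mi} apply.
\begin{itemize}
\item The primitive-stable set is open and invariant, and it contains the faithful convex cocompact representations. The group $\Out(\pi)$ acts properly discontinuously on its characters.
\item A primitive-stable $\rho$ is faithful and convex cocompact on each proper free factor.
\item Only finitely many outer automorphisms carry a primitive-stable character into a given compact set (the proof of Theorem 3.3 there, with Lemma 3.4). Hence the $\Aut(\pi)\times G$-orbit of such a $\rho$ is closed.
\end{itemize}
For any closed invariant set of lines, being uniformly quasigeodesic is likewise an open condition on $\rho$. Where it holds, the endpoints in $\partial\Ht$ depend continuously on the line and on $\rho$.

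Call a line \emph{bad} if its image lies in a horoball. This does not depend on the network, and a quasigeodesic is not bad. The next lemma is a form of the criterion of Sacker and Sell \cite{SS}.

\begin{lemma}\label{L:horo}
If a closed invariant set of lines contains no bad line, then its lines are uniformly quasigeodesic.
\end{lemma}

\begin{proof}
Write $y_j$ for the images of the vertices of a line in the set. There is a $K$, independent of the line, such that for every $j$ and every $o\in\Ht$ some $i$ with $|i-j|\le K$ has $d(o,y_i)\ge d(o,y_j)+1$. Otherwise a limit of translates would lie in a ball or a horoball.

Take $o=y_0$ and consider $d(y_0,y_j)$ for $0\le j\le m$. Iterating from the midpoint shows that its maximum is at least $m/2K-2$. The maximum is attained within $K$ of an end, and for large $m$ this end is not $0$. So $d(y_0,y_m)$ grows linearly, with uniform constants.
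\end{proof}

\subsection{Whitehead's lemma}
The \emph{Whitehead graph} of a line $L$ at a vertex $v$ of $T$ has one vertex for each edge at $v$. Two are joined when a translate of $L$ passes from one edge to the other. We recall the proof of Whitehead's lemma \cite{Wd} in the form we need.

\begin{lemma}\label{L:white}
If $L\in\PP$ and all vertices of $T$ have valence at least $3$, then some Whitehead graph of $L$ is disconnected or has a cut vertex.
\end{lemma}

\begin{proof}
By approximation we may assume that $L$ is the axis of a basis element. An edge of the Cayley tree labelled by another basis element splits $\partial\pi$ into two open sets, and no translate of $L$ joins them. Call an oriented edge of $T$ \emph{pure} if the ends beyond it all lie in one of these sets. Only finitely many edges pointing away from a base vertex are not pure. Take the endpoint of a farthest one, or the base vertex if there is none. All outward edges there are pure, both kinds occur, and edges of different kinds are not joined.
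\end{proof}

\subsection{Surfaces with one puncture}\label{SS:surf}
Let $S$ be a closed surface $\bar S$ minus a point, with $\pi_1(S)=\pi$. Fix a complete metric of finite area on $S$ with holonomy $\rho_0$, so that the universal cover is $\Ht$. For a cusp $q\in\partial\Ht$, let $w_q$ be the counterclockwise generator of its stabilizer. These elements generate the kernel $N$ of $\pi\to\pi_1(\bar S)$.

An \emph{arc} is an essential simple arc from the puncture to itself. An ideal triangulation has $2n-2$ triangles and $d=6n-6$ corners, and we view lines in its dual tree. A line \emph{takes} a lifted corner if it crosses both sides of that corner. It \emph{misses} a corner if it takes no lift of it. By Lemma~\ref{L:white}, every line of $\PP$ misses a corner of every triangulation.

If two sides of a triangle are the same arc, the triangle is a M\"obius band. We call it a \emph{M\"obius triangle}, and call the corner between these two sides a \emph{M\"obius corner}. After flipping the third side, the arc borders two different triangles.

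Let $\tilde a=(q_0,q_1)$ be an oriented lift of an arc $a$. Let $R$ and $R'$ be the regions on its left and right, in the complement of all lifts of $a$. The boundary of $R$ contains a \emph{chain} of lifts $(q_i,q_{i+1})$, $i\in\Z$. Let $\gamma$ generate the stabilizer of $R$ and this chain, chosen so that $q_i$ tends to the attracting point $\gamma^+$. Define $\gamma'$ in the same way from $R'$. If $a$ is two-sided, then $\gamma\tilde a=(q_1,q_2)$ and
\begin{equation}\label{E:two}
\gamma'=\gamma w_{q_0}.
\end{equation}
If $a$ is one-sided, there is a $g$ with $g\tilde a=(q_1,q_2)$ and $gR'=R$. There is a corresponding $g'$ with $g'R=R'$, and
\begin{equation}\label{E:one}
\gamma=gg',\qquad\gamma'=g'g,\qquad g^{-1}g'=w_{q_0}^{\pm1}.
\end{equation}

\begin{lemma}\label{L:slide}
Let $(q_0,q_1,y)$ be the triangle on the left of $\tilde a$. Suppose that the side $(q_1,y)$ is flipped over and over, and is never the arc $a$. Then $y\to\gamma^+$.
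\end{lemma}

\begin{proof}
Delete from the dual graph the edge dual to $a$. The flips do not change what remains. Each one moves a foot of the deleted edge forward past one vertex, along the boundary walk $\gamma$.
\end{proof}

\section{Generalized Fricke Spaces Are Primitive-Stable}\label{S:fricke}

Fix a cusp $q$ and put $w=w_q$.

\begin{thm}\label{T:path}
Let $\rho_t$, $0\le t\le1$, be a path of representations starting at $\rho_0$, with $\rho_t(w)$ elliptic for $t>0$. Then every $\rho_t$ is primitive-stable.
\end{thm}

\begin{cor}\label{C:ps}
Every holonomy of type \textup{(c)} is the end of such a path. Hence every representation in $\Omega$ is primitive-stable.
\end{cor}

\begin{proof}
Take a geodesic triangulation whose only vertex is the cone point, for instance a Delaunay triangulation. Add $s$ to every edge length. By L'Huilier's formula the areas of the triangles increase with $s$, so the cone angle decreases. As $s\to\infty$ the triangles become ideal. Along each edge, the offset between the two points of tangency of the incircles stays constant, and these offsets sum to zero around the vertex. So the limit is a complete surface with one cusp.
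\end{proof}

For each triangulation choose networks $f_t$ on its dual tree, continuously in $t$. The \emph{size} of an interval of $\partial\Ht$, seen from a lifted triangle $\tau$, is its visual angle from $f_t(\tau)$. For a vertex $v$ of $\tau$, lift $\rho_t(w_v)$ to the angle coordinate $x\in\R$, continuously in $t$ and with a fixed point at $t=0$. Elliptic elements fix no boundary point, and there are finitely many orbits of corners. So for some $\varepsilon>0$ the lifts satisfy
\begin{equation}\label{E:eps}
x\le\tilde w_v(x)\le x+2\pi-\varepsilon\qquad\text{for all }x,t,\tau,v.
\end{equation}

Lines that never turn the same way more than $d$ times in a row stay out of the cusp, so they are uniformly quasigeodesic for $\rho_0$. This proves Theorem~\ref{T:path} for $t=0$.

\subsection{Cut systems}
A \emph{cut system} is an $N$-invariant set of lifted corners, called cuts, with at most one in each triangle and at least two $N$-orbits at each cusp. A line \emph{avoids} it if it takes no cut.

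\begin{prop}\label{P:cuts}
Fix a triangulation. For every $t$, the lines that avoid some cut system are uniformly quasigeodesic.
\end{prop}

\begin{proof}
These lines form a closed invariant set. The statement holds at $t=0$ and is open in $t$. We assume it for $t<t_0$ and prove it for $t_0$. Fix a cut system.

\emph{Step 1: ideal triangles of definite size.} Let $t<t_0$. Let $k$ be the corner at $v$ of a triangle with vertices $v,v',v''$ in counterclockwise order. Leave the triangle through $(v,v'')$. From then on turn left, unless the corner on the left is a cut, in which case turn right. Let $\lambda(k)\in\partial\Ht$ be the endpoint of the image of this \emph{leftmost ray}.

Write $z(k)$ and $z'(k)$ for the values of $\lambda$ at the corners $v'$ and $v''$ of the same triangle. Write $k^+$ for the next corner counterclockwise around $v$. By definition,
\[
\lambda(k)=\lambda(k^+)\ \text{ if $k^+$ is not a cut},\qquad
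\lambda(k)=z'(k^+)\ \text{ if it is}.
\]
Applying this at $v''$ gives $z(k^+)=z'(k)$, unless the corner at $v''$ is a cut, in which case $z(k^+)=z(k)$.

We claim that $\lambda(k),z(k),z'(k)$ are in counterclockwise order and divide the circle into intervals of size at least $\varepsilon$. At $t=0$ they lie beyond the three sides of the triangle, so the order is right. Suppose that it is right for all corners throughout $[0,t]$.

Take the counterclockwise intervals from $z(k)$ to $z(k^+)$, some of them trivial, for $d$ consecutive corners at $v$. They form a path from a point $x$ to $\tilde w_v(x)$. Indeed, by $N$-invariance this holds modulo $2\pi$. It holds exactly at $t=0$, where no interval contains $v$, and so it holds by continuity.

Now let $k=k_0,k_1,\dots,k_m$ be consecutive corners, with $k_m$ the first cut after $k$. There are two cuts in each period, so $m<d$. Also $\lambda(k)=z'(k_m)=z(k_m^+)$. So the interval from $z(k)$ to $\lambda(k)$ is made of $m+1\le d$ of our intervals. By \eqref{E:eps}, the interval from $\lambda(k)$ to $z(k)$ has size at least $\varepsilon$. This bound is uniform and the endpoints are equicontinuous in $t$. So the order persists for all $t<t_0$, and the claim follows.

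\emph{Step 2: nested intervals.} Let $L$ avoid the cut system and cross the lifted arcs $e_j$, $j\in\Z$. Let $l_j$ and $r_j$ be the endpoints of the leftmost rays crossing $e_j$ forwards and backwards. Let $I_j$ be the closed counterclockwise interval from $r_j$ to $l_j$. If $L$ leaves the triangle above through $e_j=(v,v'')$, then $l_j=\lambda(k)$ and $r_j=z(k^+)$.

Thus $I_j$ and its complement have size at least $\varepsilon$, and $I_{j+1}\subset I_j$. At a right turn, $l_j$ moves through an interval of size at least $\varepsilon$ and $r_j$ stays fixed. At a left turn the roles are exchanged. There is one exception: if $k$ is a cut and $L$ passes between $(v,v')$ and $(v',v'')$, nothing moves.

Rightmost rays give, in the same way, nested intervals $I_j'$ from $r_j'$ to $l_j'$. For these the exceptional passage is between $(v,v'')$ and $(v',v'')$. Hence:
\begin{equation}\label{E:move}
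\begin{array}{l}
\text{at each right turn $l_j$ or $l_j'$ moves by at least $\varepsilon$;}\\
\text{at each left turn $r_j$ or $r_j'$ does.}
\end{array}
\end{equation}
Nesting and the size bound show that any ray which avoids the cuts and crosses $e_j$ forwards ends in $I_j$. The point $l_j'$ is the end of such a ray crossing backwards, so
\begin{equation}\label{E:out}
l_j'\text{ is not in the interior of }I_j.
\end{equation}

\emph{Step 3: the limit.} Let $t\to t_0$ along a sequence for which all these points converge. The sizes, the nesting, \eqref{E:move} and \eqref{E:out} persist. Suppose that $L$ is bad for $\rho_{t_0}$, with image above height $1$ in the upper half-plane.

By \eqref{E:move} and nesting, the image is unbounded in both directions, so it accumulates at $\infty$ in both. Therefore $\infty$ lies in every $I_j$ and in the closure of its complement. It is thus an endpoint of every $I_j$, and always the same endpoint. The same holds for $I_j'$.

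Since $L$ turns both ways, \eqref{E:move} shows that these two fixed endpoints are on opposite sides. Reversing $L$ if necessary, we have $l_j=r_j'=\infty$. As $j\to-\infty$, the real numbers $r_j$ decrease and the $l_j'$ increase. At each step one of them moves by a definite Euclidean amount. This contradicts \eqref{E:out}, which says $l_j'\le r_j$. So no line is bad, and Lemma~\ref{L:horo} applies.
\end{proof}

\begin{lemma}\label{L:good}
For every $t$, a line $L$ is quasigeodesic in each of the following cases.
\begin{enumerate}
\item It misses corners in two different triangles of a triangulation.
\item It crosses no lift of some arc. For a given arc the constants are uniform.
\item It misses two corners, neither of them M\"obius, of a quadrilateral formed by two different triangles of a triangulation.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1) the lifts of the two corners form a cut system. Case (2) follows by choosing a triangulation in which the arc borders two different triangles.

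For (3), lift the decomposition into the quadrilateral and the remaining triangles to the universal cover $M$ of $\bar S$. Its vertices are the elements of $\pi_1(\bar S)$. The line projects to a reduced path $\bar L$ in the dual graph.

\emph{The path $\bar L$ is embedded.} At a vertex $h$, the sides of one of the two corners lead to vertices $hA$ and $hB$. No nonempty positive word in $A,B$ is trivial. To see this, cut off the corner by a diagonal. If the triangle obtained is M\"obius, then one of $A,B$ is the square of the other and has infinite order. Otherwise its sides are three distinct arcs. No component of its complement is a disk, since $n\ge3$. So it is $\pi_1$-injective in $\bar S$, and $A,B$ generate freely.

It follows that every finite nonempty set $U$ of vertices contains an $h$ with $hA,hB\notin U$. If $\bar L$ were not embedded, a subpath would be a simple cycle enclosing such a set $U$. The cycle would then take a lift of each of the two corners. All its turns but one are turns of $L$, so this is impossible.

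\emph{Choice of cuts.} Subdivide the quadrilaterals again. We must give each vertex two triangles in which its corner is not taken by $\bar L$, using no triangle twice. By Hall's theorem \cite{Ha}, it suffices to find $2|U|$ available triangles for each finite set $U$ of vertices.

We use triangles that have an uncrossed side ending in $U$. Subsets of $U$ not joined by uncrossed edges share no such triangle, so we may assume that uncrossed edges connect $U$. Since $\bar L$ contains no cycle, some uncrossed edge leaves $U$. Adjoin its other end to get a set $U'$, which lies on one side of $\bar L$. Let $E$ count the edges within $U'$, and let $T_i$ count the triangles with exactly $i$ vertices in $U'$. Then $2E=T_2+3T_3$, and $|U'|-E+T_3\le1$ by planarity. Hence
\[
T_2+T_3=2(E-T_3)\ge2|U'|-2=2|U|.
\]
The corners chosen lift to a cut system that $L$ avoids.
\end{proof}

\subsection{Spiralling lines}
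We use the notation of \S\ref{SS:surf}. The mirror image of the next lemma holds as well.

\begin{lemma}\label{L:spiral}
Let $J$ be the closed interval from $q_1$ to $\gamma^+$ that contains $q_2,q_3,\dots$. Let $L\in\PP$, and suppose that every translate of $L$ crossing $\tilde a$ has an end in $J$. Then $L$ is not bad for $\rho_1$.
\end{lemma}

\begin{proof}
Call a crossing \emph{positive} if it is a translate of the passage from $R'$ to $R$. After a positive crossing, $L$ either converges to the forward end of the chain or leaves through a later arc of the chain. In the second case the new crossing is again positive, by the hypothesis applied to the reversed line.

Call a line \emph{monotone} if each translate crossing $\tilde a$ has one end in $J$ and the other in the corresponding interval from $\gamma'^-$ to $q_0$. Such lines are quasigeodesic for all $t$. Indeed, take a triangulation in which $a$ borders two different triangles. The apexes of the triangles on $\tilde a$ are then not on the chains. So a monotone line misses the corner at $q_0$ in $R$ and the corner at $q_1$ in $R'$, and Lemma~\ref{L:good}(1) applies.

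If $L$ is not monotone, then after reversing and translating it we may assume that $\tilde a$ is its first positive crossing. Let $x$ be its forward end, and let $H'$ be the stabilizer of $R'$. The backward end lies in $\partial H'$, or else it is $hx'$, where $1\ne h\in H'$ and $x'\in J$ is an end of a translate of $L$ crossing $\tilde a$. We claim:
\begin{enumerate}
\item[(i)] $x$ and $x'$ are fixed points of elements whose axes are quasigeodesic for all $t$, and their images never equal $\rho_t(\gamma')^\pm$;
\item[(ii)] if $h\in\langle\gamma'\rangle$, then $x=x'$.
\end{enumerate}
If $a$ is two-sided, then $x=x'=\gamma^+$. The claims follow from Lemma~\ref{L:good}(2) and \eqref{E:two}, since $\rho_t(w)$ has no fixed boundary point for $t>0$.

Let $a$ be one-sided. Then $x$ and $x'$ are infinite words $\gamma^{k_1}g\gamma^{k_2}g\cdots$ with $k_i\ge0$, which may end in $\gamma^\infty$. Let $k$ be the least finite exponent that occurs, or $0$ if none does, and put $u=\gamma^kg$. Take a trivalent spine of $S-a$ with a base point inside an edge, and attach there a loop representing $u$.

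The boundary walk $\gamma$ covers each edge of the spine twice. It takes every turn of the spine, including the passage through the base point. If $L$ contained all three subwords $uu$, $u\gamma$ and $\gamma u$, up to inversion, its Whitehead graph at the base point would contain a $4$-cycle and the others would be triangles. This contradicts Lemma~\ref{L:white}. So at most one finite exponent occurs. If $h\in\langle\gamma'\rangle$, then $L$ contains $\gamma u$, so a finite and an infinite exponent do not both occur. This proves (ii).

Since $u\gamma'u^{-1}=\gamma$, each of $x,x'$ is $u^+$ or $u^m\gamma'^+$ with $m\ge1$. The axis of $u$ is monotone, and so are the lines from $\gamma'^-$ to these points. So their images differ from $\rho_t(\gamma')^-$. If one of them had image $\rho_t(\gamma')^+$, then $\rho_t(u)$ would fix that point, and so $\rho_t(\gamma)^+=\rho_t(\gamma')^+$. By \eqref{E:one} this point would be fixed by $g$, $g'$ and $w_{q_0}$, which is impossible. This proves (i).

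By Lemma~\ref{L:good}(2), $\rho_t(H')$ is convex cocompact for all $t$, and its limit set moves by an isotopy. By (i), the images of $x,x'$ stay in the open complementary interval of the limit set in which they start. The stabilizer of that interval is $\langle\gamma'\rangle$, and it acts freely there. With (ii), this shows that the two halves of $L$ converge to different points. So $L$ is not bad.
\end{proof}

\subsection{Nested corners}
Flipping the side opposite a corner divides that corner into two halves.

\begin{lemma}\label{L:nested}
Let $c_0\supset c_1\supset\cdots$ be lifted corners at $q$. Suppose that $c_{k+1}$ is a half of $c_k$, obtained by flipping the opposite side, which is a different arc from the sides of $c_k$. Suppose also that each of the two sides is replaced infinitely often. Then, for some $k$, every line that misses $c_k$ is quasigeodesic for $\rho_1$.
\end{lemma}

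\begin{proof}
We count orientations of ideal triangles, as in Kashaev's formula for the Euler class \cite{Ka}. We omit $\rho_t$ from the notation.

\emph{Step 1: one negative triangle.} Fix $c=c_k$, and let $P$ be the set of arc-ends at $q$ between $c$ and $wc$. The translates of $P$ partition the lifted arc-ends, and $\pi$ permutes them freely. Given $\xi\in\partial\Ht$, send the ends in $hP$ to $h\xi$. The triangle of $c$ becomes a quadrilateral $(w^{-1}\xi,A\xi,B\xi,\xi)$, where $A=A_k$ and $B=B_k$ belong to $\pi$. The other triangles, which we call \emph{ordinary}, become ideal triangles.

Either diagonal divides the quadrilateral into an \emph{outer} triangle, with vertices $\xi$ and $w^{-1}\xi$, and an \emph{inner} one. Give each of the resulting $2n-1$ triangles the sign $1$, $0$ or $-1$ of its orientation. For $t>0$,
\begin{equation}\label{E:signs}
\text{the signs sum to }2n-3.
\end{equation}
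Indeed, signed area is a cocycle on the closed disk. Replacing $\xi$ by a point $o\in\Ht$ changes the total area by the area of the quadrilateral $(o,\xi,w^{-1}\xi,w^{-1}o)$, as all other edges cancel in pairs. Since $w^{-1}\xi\ne\xi$, the total is continuous in $(t,\xi)$, hence constant. For $\xi\neq q$ near $q$ and $t$ small, the outer triangle is negative and the others are positive.

Suppose that, at $t=1$,
\begin{equation}\label{E:goal}
A\xi\text{ and }B\xi\text{ lie in the open counterclockwise interval }(\xi,w^{-1}\xi).
\end{equation}
Then both outer triangles are negative. By \eqref{E:signs}, both inner triangles and all ordinary ones are positive. A line that misses $c$ then follows a chain of adjacent positive ideal triangles, turning each way at least once in any $d$ steps, and so it is quasigeodesic. It remains to achieve \eqref{E:goal}.

\emph{Step 2: fixed points keep their order.} Each edge, meaning an arc or the chosen diagonal, joins $P$ to some $hP$. It degenerates exactly when $h\xi=\xi$. These elements $h$ are represented by disjoint simple non-peripheral loops at one base point. Each is freely homotopic to a curve disjoint from some arc. By Lemma~\ref{L:good}(2), it has an attracting and a repelling point for all $t$.

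To each edge-end in $P$ assign the attracting point of its element. At $t=0$ these points are weakly ordered in $\partial\Ht-\{q\}$ as the edge-ends are. This is because the edge paths $1,h,h^2,\dots$ are disjoint after the first vertex unless they have the same end.

For $t>0$, at most two triangles degenerate at any $\xi$, by \eqref{E:signs}. Each has one or three degenerate sides. So two different edges degenerate together only if they form a M\"obius triangle, and then their fixed points agree for all $t$. Hence the cyclic order of the attracting points does not depend on $t$.

Let $V_k$ be the closed counterclockwise interval from the point of the last arc-end in $P$ to the point of the first. At $t=0$ it contains $q$. By continuity, the ordinary triangles are positive for $\xi$ in its interior. The order also shows that $V_{k+1}\subset V_k$. Finally, $V_k$ contains a solution of $A_k\xi=w^{-1}\xi$, from the last arc-end, and a solution of $A_k\xi=\xi$, from a diagonal.

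\emph{Step 3: the sides become long.} Put $t=1$. Suppose that a subsequence of $A_k$ converges in $G$. Then $\bigcap V_k$ is not a single point, since $w$ would fix that point. For $\xi$ in its interior, the ordinary triangle $(w^{-1}\xi,A_k\xi,A_{k+1}\xi)$ is positive whenever $A_{k+1}\ne A_k$. So $A_k\xi$ is monotone, and the whole sequence $A_k$ converges in $G$.

Thus $C=A_k^{-1}A_{k+1}$ tends to $1$, and infinitely often it is the element of an arc. Moving the chosen corner between the two ends of that arc changes its element to $Cw$ or $Cw^{-1}$. By Step 2 this element has fixed boundary points. But it tends to the elliptic element $w^{\pm1}$, a contradiction. So $A_k\to\infty$, and likewise $B_k\to\infty$.

Let $p$ be the center of $w$. Give an arc with element $h$ the length $d(p,hp)$. Infinitely often the new arc is longer than all earlier ones. At these times
\[
d(A_kp,B_kp)\le\max\{d(p,A_kp),d(p,B_kp)\},
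\]
so the angle at $p$ between $A_kp$ and $B_kp$ tends to $0$. Along a subsequence, $A_k\xi$ and $B_k\xi$ therefore tend to one point $\eta$, for all but two values of $\xi$. Choose $\xi$ outside these two values with $\eta\in(\xi,w^{-1}\xi)$. Then \eqref{E:goal} holds for large $k$ in the subsequence.
\end{proof}

\subsection{Proof of Theorem~\ref{T:path}}
It suffices to treat $t=1$. By Lemma~\ref{L:horo}, we must rule out a bad line $L\in\PP$. Two missed corners in one triangle give an uncrossed arc. So by Lemmas~\ref{L:white} and~\ref{L:good}, such an $L$ misses \emph{exactly one} corner of every triangulation.

\emph{Claim: $L$ does not miss two consecutive corners of a quadrilateral.} Suppose that it does. By Lemma~\ref{L:good}(3) one of them is M\"obius. Up to reflection, the quadrilateral is $(y,q_0,q_1,q_2)$, the sides $(q_0,q_1)$ and $(q_1,q_2)$ are lifts of one arc $a$, and the corners at $q_0$ and $q_1$ are missed. Since $n\ge3$, the triangle $(q_2,y',y)$ beyond the side $(q_2,y)$ is not a translate of a triangle in the quadrilateral. Triangulate the resulting pentagon in three ways.

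With the diagonals $(q_0,q_2)$ and $(q_0,y')$, the missed corner is the one at $q_1$. So no corner is missed in $(y,q_0,y')$, in $(q_0,q_2,y')$, or outside the pentagon. With the diagonals $(q_1,y)$ and $(q_1,y')$, the missed corner is the one at $q_0$. So none is missed in $(q_1,q_2,y')$.

With the diagonals $(q_0,y')$ and $(q_1,y')$, the missed corner must therefore lie in $(q_0,q_1,y')$. It is not at $y'$, for then the larger corner at $y'$ of $(q_0,q_2,y')$ would be missed. It is not at $q_1$, by Lemma~\ref{L:good}(3) applied to $(y,q_0,q_1,y')$. So it is at $q_0$.

We may thus replace $y$ by $y'$ and repeat forever. Lemma~\ref{L:slide}, applied to the arc $(q_0,q_2)$, gives $y\to\gamma^+$. Then $L$ satisfies the hypothesis of Lemma~\ref{L:spiral} for $a$. This contradiction proves the claim.

Now let $c$ be the missed corner of any triangulation, and let $e$ be the opposite side. Suppose that $e$ is the same arc as a side of $c$. Then the triangle is M\"obius, and a translate of $L$ entering it through the remaining side must cross lifts of $e$ forever. It converges to the forward end of the chain of that side, contrary to Lemma~\ref{L:spiral}.

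So we can flip $e$. The new missed corner lies in the quadrilateral of the flip. It is not part of the corner opposite $c$, since that corner is not missed. By the claim it is not a corner adjacent to $c$. So it is a half of $c$.

Repeating gives nested missed corners $c_0\supset c_1\supset\cdots$. If one side is eventually constant, Lemmas~\ref{L:slide} and~\ref{L:spiral} show that $L$ is not bad. Otherwise Lemma~\ref{L:nested} does. \qed

\section{Classification of Characters by Length Reduction}\label{S:classify}

Let $\D$ be the set of representations that are discrete and faithful on every proper free factor. Each proper factor lies in one of rank $n-1\ge2$. A limit of discrete faithful representations of a nonabelian free group is discrete and faithful \cite{Jo}, so $\D$ is closed. By Corollary~\ref{C:ps}, $\overline\Omega\subset\D$. Theorem~B therefore follows from the next result.

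\begin{thm}\label{T:classify}
Every primitive-stable representation lies in $\Omega$. Every $\rho\in\D-\Omega$ lies in $\overline\Omega$ and satisfies one of the following.
\begin{enumerate}
\item It is discrete and faithful, and its image contains a parabolic.
\item It sends the peripheral element of some once-punctured surface with fundamental group $\pi$ to a parabolic or to $1$. The closure of its orbit contains the holonomy of a closed hyperbolic surface.
\end{enumerate}
\end{thm}

\subsection{Minimal networks}
Fix $\rho\in\D$, and let $\mathcal O\subset\D$ be the closure of its $\Aut(\pi)\times G$-orbit. The \emph{length} of a network is the sum of the lengths of the edges of $T/\pi$. Let $\ell$ be the infimum of this length over networks for $\rho$. By approximation, every network for a member of $\mathcal O$ has length at least $\ell$.

After pruning, straightening and inserting edges of length zero, any network becomes trivalent. After applying $\Aut(\pi)\times G$, it is defined on one of finitely many trees and sends a base vertex to a fixed point of $\Ht$. The normalized pairs $(\sigma,f)$ with $\sigma\in\mathcal O$ and length at most $\ell+1$ form a compact set. So there are \emph{minimal} pairs, of length $\ell$.

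\begin{lemma}\label{L:min}
In a minimal pair no edge has length zero, and all angles are $2\pi/3$. Moreover, $f$ is injective on any reduced edge path that passes at most once over some edge $e$ of $T/\pi$.
\end{lemma}

\begin{proof}
The edges of length zero form a forest, because a primitive element has no fixed point in $\Ht$. Collapse them. Two edges meeting at an angle less than $2\pi/3$ could be shortened by inserting a Steiner point. This proves the first sentence.

Let $T_1$ be a component of $T$ minus the lifts of $e$. Its stabilizer $H$ is a proper free factor, so $f(T_1)$ is a locally finite plane graph with a free cocompact action of $H$. If the immersion $f|T_1$ is not injective, this graph has a bounded complementary region. It also has an unbounded one, since $H$ is free. Delete the orbit of an edge that separates a bounded region from an unbounded one. The graph stays connected, because a bounded region has trivial stabilizer and so loses at most one edge. Repeating gives a shorter $H$-tree with the same vertices, which can replace $T_1$. So $f|T_1$ is injective.

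Let a lift $\tilde e$ join components $T_1$ and $T_2$. If $f$ identified two points of $T_1\cup\tilde e\cup T_2$, we could reattach $\tilde e$ there and shorten it.
\end{proof}

A \emph{face} is a line whose image turns left at every vertex. Pulling back a neighborhood by $f$ thickens $T/\pi$ to a surface, and the orbits of faces are its boundary components. We parametrize a face by $c:\R\to\Ht$, one edge per unit, so that $c(s+m)=w\,c(s)$. Here $w$ is the boundary element, which preserves orientation. We omit $\sigma$ from the notation.

\subsection{The geometry of a face}
\begin{lemma}\label{L:hopf}
Suppose that $c$ is injective on each closed interval of length $m$. Then $w$ has a fixed point $z\in\Ht\cup\partial\Ht$ that lies strictly to the left of every edge. If $z\in\Ht$, then $m$ consecutive edges subtend a total angle less than $2\pi$ at $z$.
\end{lemma}

\begin{proof}
We use Hopf's secant homotopy \cite{Ho}. Let $z$ be the center, the parabolic point, or the attracting point of $w$. It is not on $c$. Let $\nu$ be the unit vector field pointing away from $z$.

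For $0<u\le m$, consider the angle at $c(s)$ from $\nu$ to the geodesic towards $c(s+u)$. It is continuous in $(s,u)$ and periodic in $s$. For $u=m$ it never vanishes, so it has degree zero. Letting $u\to0$, the angle $\psi$ from $\nu$ to the tangent of $c$, interpolated at the vertices, also has degree zero.

Along an edge $\psi$ cannot cross a multiple of $\pi$, and at a vertex it increases. So $\psi$ stays in $(0,\pi)$ or in $(-\pi,0)$. In the second case it would increase along the edges too, which is impossible. Thus $z$ is on the left.

If $z\in\Ht$, then $c$ is a polar graph $r(\phi)$ whose period $\theta$ is the total angle. The function $r(\phi+2\pi)-r(\phi)$ has mean zero, so it vanishes somewhere. If $\theta\ge2\pi$, this contradicts the hypothesis.
\end{proof}

When Lemma~\ref{L:hopf} applies to every face, join each edge of each face to its point $z$ by a triangle. The triangles form a hyperbolic surface with holonomy $\sigma$. An elliptic $w$ gives a cone point of angle less than $2\pi$, and a parabolic $w$ gives a cusp. A hyperbolic $w$ gives an end whose metric completion adds a closed geodesic \cite[\S3.4]{Th}.

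\begin{lemma}\label{L:many}
Suppose that a minimal pair $(\sigma,f)$ has at least two boundary components. Then $\sigma$, and every member of $\D$ near it, is discrete and faithful. If $\sigma$ is primitive-stable, it is of type \textup{(a)}.
\end{lemma}

\begin{proof}
Each face passes over some edge $e$ exactly once per period. So $w$ is primitive, and it is neither elliptic nor trivial.

Suppose that $c(s)=c(s')$ with $0<s'-s\le m$. By Lemma~\ref{L:min}, $c(s)$ lies inside a lift $[u,v]$ of $e$, and $c(s')$ lies inside its translate by $w$. So $u$, $x=c(s'-m)$, $wx$ and $v$ lie on this edge in that order. Replace $e$ by the stem $[u,x]$ and the loop $[x,wx]$. This is a network, since $w$ and the rest of the graph generate $\pi$ freely. It is shorter, a contradiction.

So Lemma~\ref{L:hopf} applies, and we get a complete surface with cusps and geodesic boundary. For a nearby member of $\D$, each $w$ still has an ideal fixed point to the left of its face, and the same construction works. If $\sigma$ is primitive-stable, no $w$ is parabolic.
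\end{proof}

Suppose now that there is only one boundary component. For an edge $e=[u,v]$ of the face, write $w=e\alpha e^{\mp1}\beta$, where the paths $\alpha,\beta$ do not involve $e$. The \emph{push} of $e$ replaces $[u,v]$ by $[wu,v]$, equivariantly. It is given by the automorphism $e\mapsto\beta^{-1}e^{\pm1}\alpha^{-1}$ of the fundamental groupoid. Substitution shows that this takes $w$ to a conjugate of $w^{\pm1}$.

Call such a pair \emph{taut} if:
\begin{itemize}
\item all angles are $2\pi/3$;
\item any $m-1$ consecutive edges of the face are embedded;
\item each push increases the length, or preserves it and leaves all angles equal to $2\pi/3$.
\end{itemize}
Minimal pairs with one boundary component are taut, by Lemma~\ref{L:min}.

\begin{lemma}\label{L:taut}
Let $(\sigma,f)$ be taut. If $\sigma(w)\neq1$, then $\sigma\in\Omega$. If $\sigma(w)=1$, then $\sigma$ is the holonomy of a closed hyperbolic surface.
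\end{lemma}

\begin{proof}
If $\sigma(w)=1$, the face bounds a convex polygon, which we glue to the graph. Assume that $\sigma(w)\ne1$.

First, $w$ fixes no vertex $v$ of the face. Suppose that it does, and let $[u,v]$ and $[v,u']$ be the adjacent edges. Pushing either one preserves the length and rotates that edge about $v$. If one of them is not a loop of $T/\pi$, pushing it leaves the other two edges at $v$ in place and so changes the angles. If both are the same loop, the angles are preserved only if $wu=u'$. Then $m-2$ consecutive edges close up. Both cases contradict tautness.

Now suppose that $w\,c(s)=c(s')$ with $s\le s'<s+m$. By tautness, $[s,s']$ contains no whole edge. If both points lie on one edge $[u,v]$, then
\[
d(wu,v)\le d(u,c(s))+d(c(s'),v)\le d(u,v).
\]
If they lie inside consecutive edges $[u,v]$ and $[v,u']$, the same triangle inequalities give
\[
d(wu,v)+d(wv,u')\le d(u,v)+d(v,u').
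\]
No push shortens, so equality holds throughout. In the first case $w$ fixes $c(s)$, and $c(s)$ lies on the segment $[wu,v]$, so $c(s)$ is a vertex. In the second case $c(s')$ lies on $[wu,v]$ and $d(c(s),v)=d(c(s'),v)$, so $wv=v$. Both are excluded. Hence Lemma~\ref{L:hopf} applies, and the surface it gives is of type (a), (b) or (c).
\end{proof}

\subsection{Proof of Theorem~\ref{T:classify}}
Let $\rho$ be primitive-stable. Its orbit is closed, so it has a minimal network. It is not the holonomy of a closed surface, since the infinite group of point-pushing maps would fix its character. By Lemmas~\ref{L:many} and~\ref{L:taut}, $\rho\in\Omega$. So $\Omega$ is the primitive-stable set. In particular it is open.

Let $\rho\in\D-\Omega$. Then $\mathcal O$ is disjoint from $\Omega$. If some minimal pair has two or more boundary components, Lemma~\ref{L:many} puts $\rho$ in case (1). Opening the cusps shows that $\rho\in\overline\Omega$.

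Otherwise, by Lemma~\ref{L:taut}, every minimal pair has one boundary component and $\sigma(w)=1$. For small $\delta$, the pairs of length at most $\ell+\delta$ are close to minimal ones. So they have one boundary component, any $m-1$ consecutive edges of the face are embedded, and $\sigma(w)$ is close to $1$. A push then moves an edge only slightly. It preserves the cyclic orders at the vertices, and hence preserves $\tr^2\sigma(w)$.

Minimize the length on any level set of $\tr^2\sigma(w)$ in this compact set of pairs. The minimizer is taut, because moving vertices and pushing edges stay within the level set. By Lemma~\ref{L:taut}, the level is $4$. So there are pairs $(\sigma_k,f_k)$ from the orbit of $\rho$ that converge to a minimal pair $(j,f)$, with $\sigma_k(w)$ parabolic or trivial. This is case (2).

It remains to show that $\rho\in\overline\Omega$. The map $\sigma\mapsto\sigma(w)$ is a submersion at $j$. Indeed, the cokernel of its derivative is $H^2(\pi_1(\bar S);\mathfrak{sl}_2)$, which vanishes by duality (compare \cite{Go84}). So near $j$, the representations for which $\sigma(w)$ is a small clockwise rotation form a path-connected set $U$. Those whose center lies well inside the polygon are of type (c), by coning the face. Corollary~\ref{C:ps} and Theorem~\ref{T:path} now give $U\subset\Omega$. We are done unless $\sigma_k(w)$ is a parabolic that moves points counterclockwise, for all large $k$.

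Suppose that it is. The triangulation dual to the network has a two-sided arc, since each triangle has an even number of one-sided sides. Orient a lift so that the region $R$ on its left has non-cyclic stabilizer. Then the limit set of $R$ runs counterclockwise from $\gamma^+$ through some further fixed point $y$ to $\gamma^-$. At $j$ we have $\gamma'^\pm=\gamma^\pm$.

By \eqref{E:two}, at $\sigma_k$ the point $\gamma'^+$ lies strictly counterclockwise from $\gamma^+$, or $\gamma'^-$ lies strictly clockwise from $\gamma^-$. Either way, $\{\gamma'^+,\gamma'^-\}$ separates $y$ from one of $\gamma^\pm$. So the images of the subtrees in $R$ and $R'$ cross. We can then replace the edge joining them by one of length zero. For large $k$ this gives a network shorter than $\ell$, a contradiction. \qed

\section{The Action of the Automorphism Group on Characters}\label{S:action}

Call a subgroup of $G$ \emph{large} if its closure contains $G^0=\PSL(2,\R)$. By J\o rgensen's inequality \cite{Jo}, two elements close enough to $1$ generate a large group unless their commutator has trace $2$. Every large group contains such a pair, so generating a large group is an open condition.

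Let $\mathcal R_\omega$ be the open set of representations of class $\omega$ that are large on some proper free factor. Let $\mathcal A_\omega\subset\Aut(\pi)$ be the stabilizer of $\omega$. It preserves Haar measure, since $G$ is unimodular.

\begin{lemma}\label{L:red}
Every $\mathcal A_\omega$-orbit in $\mathcal R_\omega$ is dense in $\mathcal R_\omega$. Every invariant Radon measure on $\mathcal R_\omega$ is a multiple of Haar measure.
\end{lemma}

\begin{proof}
We follow \cite{GM}, with the trivial representation replaced as follows. Fix a reflection, and let $\iota_\omega$ be the representation of class $\omega$ into the group it generates. If $g\ne1$, then $\langle g,h\rangle$ is large for generic $h$ near $1$ or near the reflection. To see this, use the pair $h^2$, $gh^2g^{-1}$.

Let $(g_1,\dots,g_n)$ have class $\omega'$, with $\langle g_1,\dots,g_{n-1}\rangle$ large and, say, $g_1\ne1$. Let $(h_1,\dots,h_n)$ be generic and near $\iota_{\omega'}$. Multiplying by orientation-preserving words in the other entries, we can move $g_n$ as close to $h_n$ as we like. Since $\langle g_1,h_n\rangle$ is large, we can then move $g_2,\dots,g_{n-1}$ close to $h_2,\dots,h_{n-1}$. Since $\langle h_2,h_n\rangle$ is large, we can finally move $g_1$ close to $h_1$.

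An automorphism taking $\omega'$ to $\omega$ takes $\iota_{\omega'}$ to $\iota_\omega$. So every $\mathcal A_\omega$-orbit in $\mathcal R_\omega$ is dense in some neighborhood of $\iota_\omega$. Every nonempty invariant open subset of $\mathcal R_\omega$ meets that neighborhood, so it contains the orbit. This proves density.

Choose an open box $W=\prod W_i$ near $\iota_\omega$ in which any two entries generate a large group. Let $\mu$ be an invariant Radon measure, and condition it on all entries but the $i$th, taken in the box. Almost every conditional measure is invariant under a dense subgroup of $G^0$, so it is a Haar measure. This holds for each $i$, so $\mu|W$ is a multiple of Haar measure. The translates of $W$ cover $\mathcal R_\omega$.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Theorem~B(1) and \S\ref{SS:ps}, $\Omega_\omega$ is open and the action on it is properly discontinuous.

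For $1\ne h\in\pi$, the condition that $\rho(h)$ is parabolic or trivial is algebraic. It is nontrivial on each component, since each contains faithful convex cocompact representations. So almost every representation is faithful and has no parabolics. By Theorem~\ref{T:classify}, $\overline\Omega-\Omega$ has measure zero.

Let $\rho\notin\overline\Omega$ be faithful, of class $\omega$. By Theorem~B(2), some free factor of rank $n-1$ has non-discrete image. That image is a nonabelian free group, so it is Zariski dense and hence large. Thus $\mathcal R_\omega$ contains all faithful representations of class $\omega$ outside $\overline\Omega$. It is disjoint from $\overline\Omega=\D$, so it is dense and of full measure in the complement.

Lemma~\ref{L:red} now gives the density of orbits. Conjugation is free and proper on Zariski dense representations, so invariant Radon measures on characters lift to invariant Radon measures on representations. The lemma therefore gives uniqueness of the measure. Applying uniqueness to the restriction of Haar measure to an invariant set gives ergodicity.
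\end{proof}

\end{document}
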